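\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\H{\mathcal H}
\def\V{\mathcal V}
\def\U{\mathcal U}
\def\E{\mathcal E}
\def\ZZ{\mathcal Z}
\def\M{\check{\mathcal M}}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\fg{\mathfrak g}
\def\fu{\mathfrak u}
\def\gl{\mathfrak{gl}}
\def\cl{\operatorname{cl}}
\def\Hom{\operatorname{Hom}}
\def\GL{\operatorname{GL}}

\begin{document}
\title[Equations for zero loci of normal functions]{Equations of optimal degree for zero loci of admissible normal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

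\begin{abstract}
We show that the zero locus of an admissible normal function $\nu$, with values in a fixed variation of Hodge structure of weight $-1$, is cut out by polynomials whose degree is at most quadratic in the cohomology class of $\nu$. The exponent is optimal, and nothing is assumed about the boundary or the singularities of $\nu$. We obtain the optimal exponent in every negative weight. This sharpens the algebraicity theorem of Brosnan--Pearlstein and Schnell. For each individual $\nu$, we also determine the exponent of growth of the degree of its $k$-torsion locus.
\end{abstract}

\maketitle

\section{Introduction}

Let $\H$ be a polarizable variation of pure Hodge structure of weight $w<0$, with torsion-free integral structure $\H_\Z$, over a smooth quasi-projective complex variety $S\subset\PP^M$. The groups $\H_{s,\C}/(F^0+\H_{s,\Z})$ are the fibers of a holomorphic family $J(\H)\to S$. An admissible normal function \cite{Sa1} is a section $\nu$ of this family which comes from an extension of $\Z(0)$ by $\H$ in the category of admissible variations of mixed Hodge structure. We write $\ZZ(\nu)$ for its zero locus.

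For $w=-1$, Green and Griffiths conjectured that $\ZZ(\nu)$ is algebraic. Brosnan and Pearlstein proved this for curves in \cite{BP1}. In \cite{BP2} they treated a smooth boundary divisor and, up to one deferred step, torsion singularities; see also Saito \cite{Sa2}. The conjecture is now known in full:

\begin{theorem}[Brosnan--Pearlstein \cite{BP3}]\label{thm:BP}
The zero locus of an admissible normal function is a closed algebraic subset of $S$.
\end{theorem}

Other proofs are due to Schnell \cite{Sc} (for $w=-1$), Kato--Nakayama--Usui \cite{KNU} and Bakker--Brunebarbe--Klingler--Tsimerman \cite{BBKT}. These results do not bound the degrees of the equations of $\ZZ(\nu)$. Since $J(\H)$ is usually not algebraic, there are no theta functions from which such equations could be read off.

Fix a norm on $H^1(S,\H_\R)$. Let $\cl(\nu)$ be the cohomology class of $\nu$, and set
$$
|\nu|=1+\|\cl(\nu)\|,\qquad e=\max(w+3,0).
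$$
Thus $e=2$ in the case $w=-1$ of the conjecture. If $J(\H)$ is an abelian scheme, $|\nu|^2$ is comparable to $1$ plus the N\'eron--Tate height of $\nu$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, for every admissible normal function $\nu:S\to J(\H)$, the locus $\ZZ(\nu)$ is the common zero set in $S$ of homogeneous polynomials of degree at most $C|\nu|^e$.
\end{theorem}

\begin{corollary}\label{cor:degree}
The degrees of the irreducible components of $\ZZ(\nu)$ of codimension $i$ in $S$ add up to at most $(C|\nu|^e)^i\deg S$.
\end{corollary}

The exponents cannot be lowered. Let $S$ be an abelian variety ($w=-1$) or a torus ($w=-2$) of dimension $d$, let $\H$ be the constant variation $H_1(S)$, and let $\nu$ be multiplication by $k$. Then $|\nu|$ is comparable to $k$, and $\ZZ(\nu)$ consists of $k^{ed}$ points. Products with a projective space give the other codimensions. Note that the theorem says more than the corollary, which by itself would only yield equations of degree $O(|\nu|^{e\dim S})$.

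The proof shows that algebraic groups are responsible for all the polynomial growth. Call a Hodge structure or variation $U$ of weight $w$ \emph{semiabelian} if $F^{-1}U_\C=U_\C$. Then $J(U)$ is an abelian variety if $w=-1$, a torus if $w=-2$, and zero otherwise. By the degree of an algebraic set we mean the sum of the degrees of all its irreducible components, isolated points included.

\begin{theorem}\label{thm:sub}
Suppose that $\H$ has no non-zero semiabelian subvariation. Then there is a dense Zariski open set $S^\circ\subset S$ such that, for every $\epsilon>0$ and every admissible normal function $\nu:S\to J(\H)$,
$$
\deg(\ZZ(\nu)\cap S^\circ)\le C_\epsilon|\nu|^\epsilon,
$$
where $C_\epsilon$ does not depend on $\nu$.
\end{theorem}

We can also find the correct exponent for the multiples of any one normal function. Let $\U$ be a semiabelian variation on a smooth variety $Y$, and trivialize it, with fiber $U$, on the universal cover. Call a section of $J(\U)$ \emph{dominant} if the vectors of $U_\R$ which represent its values form a set with non-empty interior. For $w=-1$, this says that the Betti map \cite{ACZ} of the section is somewhere submersive. Let $\rho(\nu)$ be the largest rank of a saturated semiabelian subvariation $\U\subset f^*\H$, where $f:Y\to S$ is a morphism from a smooth variety, such that a positive multiple of $f^*\nu$ is a dominant section of $J(\U)$. We allow $Y$ to be a point and $\U$ to be zero, so $\rho(\nu)$ is defined as soon as $\nu$ takes a torsion value.

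\begin{theorem}\label{thm:growth}
Let $\nu$ be an admissible normal function which takes a torsion value. For every $\epsilon>0$ we have $\deg\ZZ(k\nu)=O(k^{\rho(\nu)+\epsilon})$. Conversely, there are $\gamma>0$ and an integer $l\geq1$ such that $\deg\ZZ(k\nu)\geq\gamma k^{\rho(\nu)}$ for all large multiples $k$ of $l$. In particular,
$$
\limsup_{k\to\infty}\frac{\log\deg\ZZ(k\nu)}{\log k}=\rho(\nu)
$$
is an integer, and it is even if $w=-1$.
\end{theorem}

The closest earlier quantitative results are the following. Corvaja, Demeio, Masser and Zannier \cite{CDMZ} count the torsion values of a section of an elliptic scheme over a curve, using the definability and boundedness of the Betti map. Kerr and Tayou \cite{KT} prove that $\ZZ(k\nu)$ equidistributes on compact sets for dominant sections of abelian schemes. They, and Gao and Zhang \cite{GZ}, also study the positive-dimensional part of the torsion locus for general $\H$. For pure variations, Urbanik bounds the degrees of Hodge loci by counting lattice points \cite{U1}, and proves a subpolynomial bound for the number of isolated atypical special points \cite{U2}. Theorem~\ref{thm:sub} is in the spirit of the last result.

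As in \cite{BP2}, we view a zero of $\nu$ as a point at which the weight filtration has an integral grading preserving the Hodge filtration. The real gradings of this kind form a definable set, which is bounded by \cite{BP3}. In \S3 we use the mixed Ax--Schanuel theorem to describe the semialgebraic subsets of this set, uniformly in $\nu$. Theorem~\ref{thm:sub} then follows from the Pila--Wilkie theorem, as in the method of Pila and Zannier \cite{PZ}. In \S4 we split off the semiabelian part of $\H$ over finitely many subvarieties of $S$, and handle that part with heights. Theorem~\ref{thm:growth} is proved in \S5.

\begin{remark}
We use Theorem~\ref{thm:BP} and do not reprove it. Our constants depend on $S$ and $\H$, and are not explicit. We have not removed the $\epsilon$ from Theorems~\ref{thm:sub} and~\ref{thm:growth}. When $\rho(\nu)=0$, removing it from the latter amounts to the algebraicity of the whole torsion locus, which is a statement of Zilber--Pink type. There is no such loss in Theorem~\ref{thm:main}.
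\end{remark}

\section{Preliminary Results}

Varieties are irreducible and come with a locally closed projective embedding. Definable means definable in $\R_{\mathrm{an},\exp}$, which is o-minimal and has analytic cell decomposition \cite{DM}. In \S\S2--4, the constants implied by $\ll$ are independent of $\nu$.

\subsection{Degrees}\label{ss:deg}
We use two standard facts about a closed algebraic subset $Z$ of a variety $X$.
\begin{itemize}
\item[(a)] $Z$ is cut out in $X$ by forms of degree $\deg Z$. (Take cones over its components.)
\item[(b)] If $Z$ is cut out by forms of degree at most $D$, then its components of codimension $i$ have total degree at most $D^i\deg X$. (They are components of the zero set of $i$ general forms of degree $D$ vanishing on $Z$. Apply B\'ezout's inequality \cite[Example 12.3.1]{Fu}.)
\end{itemize}
By (b), Corollary~\ref{cor:degree} follows from Theorem~\ref{thm:main}.

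\subsection{Vertical strips}
By the theorem of the fixed part \cite{SZ}, an admissible normal function whose class in $H^1(S,\H_\Z)$ vanishes is the image of a constant $c\in H^0(S,\H_\C)$. The group $H^1(S,\H_\Z)$ is finitely generated. We can therefore fix admissible normal functions $\nu_1,\dots,\nu_m$ such that every $\nu$ can be written as
\begin{equation}\label{eq:nu}
\nu=\sum_j n_j\nu_j+c,\qquad n\in\Z^m,\quad \|n\|\ll|\nu|,\quad c\in H^0(S,\H_\C).
\end{equation}
Together, the $\nu_j$ define an admissible extension
$$
0\to\H\to\V\to\Z(0)^m\to0 .
$$

Cover a normal crossing compactification of $S$ by finitely many polydisks, each relatively compact in a larger one. Replace each boundary coordinate $s_j$ by $z_j$, where $s_j=e^{2\pi iz_j}$, $|\mathrm{Re}\,z_j|<1$ and $\mathrm{Im}\,z_j>1$. We obtain a finite disjoint union $\Omega$ of products of strips and disks, and a definable surjective local biholomorphism $\pi:\Omega\to S$. Trivialize $\pi^*\V_\Z$, with fiber $V_\Z=H_\Z\oplus\Z^m$. The Hodge filtration of $\V$ becomes a holomorphic map
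$$
F:\Omega\to\M
$$
to a flag variety of $V_\C$. By the local normal form of an admissible period map, $F$ is definable \cite[\S\S4--5]{BBKT}.

For $\nu$ as in \eqref{eq:nu}, we regard $c$ as a locally constant $H_\C$-valued function on $\Omega$. For $z\in\Omega$ and $A\subset\Omega$, put
$$
\tilde\nu(z)=\{\,b\in H_\C\mid n+b-c\in F^0(z)\,\},\qquad
B_\nu(A)=H_\R\cap\bigcup_{z\in A}\tilde\nu(z).
$$
These sets vary in definable families with parameters $(n,c)$, provided $A$ is definable. The set $\tilde\nu(z)$ is a coset of $F^0(z)\cap H_\C$ which lifts $\nu(\pi(z))$. Hence $\nu(\pi(z))=0$ if and only if $\tilde\nu(z)$ meets $H_\Z$.

A mixed Hodge structure has no non-zero real vector in $F^0\cap W_{-1}$. In particular, $\tilde\nu(z)$ contains at most one real point. Such a point is the same thing as a real grading of the extension $\nu(\pi(z))$ which preserves its Hodge filtration. Finally, by horizontality, every smooth path $(z(\tau),b(\tau))$ with $b(\tau)\in\tilde\nu(z(\tau))$ satisfies
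\begin{equation}\label{eq:hor}
b'(\tau)\in F^{-1}(z(\tau)).
\end{equation}

\subsection{Real and integral gradings}
The $\mathfrak{sl}_2$-splitting attaches to every real mixed Hodge structure a real grading $\hat Y$ of its weight filtration, and it does so functorially. For an admissible variation with unipotent monodromy, $\hat Y$ is bounded on vertical strips \cite[Corollary 2.34]{BP3}. The quasi-unipotent case follows by taking roots of the coordinates.

\begin{lemma}\label{lem:bounded}
The constant $c$ in \eqref{eq:nu} can be chosen so that $\|b\|\ll|\nu|$ for all $b\in B_\nu(\Omega)$.
\end{lemma}

\begin{proof}
Let $H'$ be a real Hodge structure of weight $w$, and let $u\in H'_\C/F^0$. Let $H'\oplus\R e_0$ be the extension of $\R(0)$ by $H'$ in which $e_0+u\in F^0$. The kernel of $\hat Y$ is spanned by $e_0+r(u)$ for a unique $r(u)\in H'_\R$. By functoriality, $r$ commutes with morphisms of Hodge structures, and $r(u)=u$ for real $u$. The map $r$ is also $\R$-linear, as one sees by restricting an extension of $\R(0)^2$ to the lines in $\R(0)^2$.

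Write $r_z$ for this map at $z\in\Omega$. If $b\in\tilde\nu(z)$ is real, then
$$
b=r_z(\tilde\nu(z))=\sum_j n_j\,r_z(\tilde\nu_j(z))+r(c),
$$
where $r(c)$ is computed in the constant Hodge structure $H^0(S,\H)$. The functions $r_z(\tilde\nu_j(z))$ are bounded on $\Omega$ by the result just quoted. Subtracting an element of $H^0(S,\H_\Z)$ from $c$ does not change $\nu$, and brings $r(c)$ into a fixed bounded set.
\end{proof}

\begin{lemma}\label{lem:count}
For every Zariski open set $S^\circ\subset S$ and every choice of $c$,
$$
\deg(\ZZ(\nu)\cap S^\circ)\ll\#\bigl(B_\nu(\pi^{-1}S^\circ)\cap H_\Z\bigr).
$$
\end{lemma}

\begin{proof}
Let $L\subset\PP^M$ be a general linear space of codimension $i$. The number of points in which $L$ meets the $i$-dimensional components of $\ZZ(\nu)\cap S^\circ$ is their total degree, and these points are isolated in $\ZZ(\nu)\cap L$. Each of them lifts to an isolated point of
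$$
\{\,z\in\Omega\mid b\in\tilde\nu(z),\ \pi(z)\in L\,\}
$$
for some integral $b\in B_\nu(\pi^{-1}S^\circ)$. These sets form a definable family with parameters $(n,c,b,L)$, so the number of their isolated points is uniformly bounded.
\end{proof}

We count lattice points with the theorem of Pila and Wilkie \cite[Theorem 1.9]{PW}. It implies that a member of a definable family which contains no semialgebraic arc has at most $C_\epsilon T^\epsilon$ rational points of height at most $T$, where $C_\epsilon$ depends only on $\epsilon$ and the family.

\subsection{Monodromy orbits}
A \emph{branch} of a closed subvariety $Y\subset S$ is an irreducible component $A$ of the analytic set $\pi^{-1}(Y)$. Let $G_A\subset\GL(V_\Q)$ be the connected algebraic monodromy group of $\V$ on a resolution of $Y$, computed in the trivialization along $A$. Let $\fg_A$ be its Lie algebra. By Andr\'e's theorem \cite[Theorem 1]{An}, $G_A$ is normal in the generic Mumford--Tate group. Hence $\fg_A$ is a mixed Hodge substructure of $\gl(V)$ at every point of $A$. Put
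$$
\fu=W_{-1}\gl(V_\Q)=\Hom(\Q^m,H_\Q),\qquad \fu_A=\fg_A\cap\fu,\qquad U_A=\fu_A(n)\subset H_\Q .
$$
Then $\fu_A$ and $U_A$ are Hodge structures of weight $w$ at every point of $A$. Only $U_A$ depends on $\nu$.

We need the Ax--Schanuel theorem of Chiu \cite{Ch} and Gao--Klingler \cite{GK} in the following form; see \cite[Theorem 1.1]{GK} and the paragraph after it. A bar over a subset of $\M$ denotes its Zariski closure.

\begin{theorem}\label{thm:AS}
If $A$ is a branch of $Y$, then $F(A)$ lies in a single orbit $O_A$ of $G_A(\C)$. If $\Sigma\subset A$ is a connected, locally closed complex submanifold and $\pi(\Sigma)$ is Zariski dense in $Y$, then
$$
\dim O_A-\dim A\le\dim\overline{F(\Sigma)}-\dim\Sigma .
$$
\end{theorem}

\begin{lemma}\label{lem:d0}
The degree of $\overline{O_A}$ in the Pl\"ucker embedding of $\M$ is bounded by a constant $d_0$ independent of $A$.
\end{lemma}

\begin{proof}
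Fix $z\in A$, and let $\mathfrak q=\bigoplus_{p<0}\fg_A^{p,q}$ with respect to Deligne's bigrading at $z$. This is a complement to $F^0\fg_{A,\C}$, and it consists of nilpotent matrices. So $\overline{O_A}$ is the closure of the image of $\mathfrak q$ under $\xi\mapsto e^\xi F(z)$. This map is given by polynomials whose degrees are bounded in terms of $\M$ alone.
\end{proof}

\begin{lemma}\label{lem:strict}
Let $A$ be a branch.
\begin{itemize}
\item[(a)] If $z\in A$, $b\in\tilde\nu(z)$ is real and $v=n+b-c$, then $\fg_{A,\C}\,v=U_{A,\C}$.
\item[(b)] If $(z(\tau),b(\tau))$ is a smooth path in $A\times H_\R$ with $b(\tau)\in\tilde\nu(z(\tau))$, then $b(\tau)$ stays in one coset of $U_{A,\R}$.
\end{itemize}
\end{lemma}

\begin{proof}
Monodromy fixes $c$ and acts trivially on $V/H$. Hence $\xi\mapsto\xi v=\xi(n+b)$ is a real linear map from $\fg_A$ to $H$. Since $v\in F^0(z)$, it is a morphism of real mixed Hodge structures. As $H$ has weight $w$, strictness shows that its image is the image of $W_w\fg_A=\fu_A$. This proves (a).

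In (b), the path $F(z(\tau))$ lies in $O_A$, so its velocity at any given time is induced by some $\xi\in\fg_{A,\C}$. Differentiating the relation $v(\tau)\in F^0(z(\tau))$ gives $b'-\xi v\in F^0$. By (a), the image of $b'$ in $H/U_A$ is a real vector in $F^0$. It is therefore zero.
\end{proof}

\section{Semialgebraic Families of Gradings}

We first single out a class of branches which does not depend on $\nu$, and for which only finitely many spaces $\fu_A$ occur. This is a form of the geometric Zilber--Pink theorem; compare \cite{HP,Ga,BKU} and, for mixed variations, \cite[Theorem 7.1]{BU}. We prove the version that we need by the known argument that a countable definable set is finite.

Consider the pairs $(A,O)$ in which $O\subset\M$ is a closed subvariety of degree at most $d_0$ and $A$ is an irreducible component of $F^{-1}(O)$. They form a definable family. Indeed, the varieties $O$ are parametrized by a constructible set. The regular loci of the sets $F^{-1}(O)$ then form a definable family, and the sets $A$ are the closures of their connected components. Put $\delta(A,O)=\dim O-\dim A$.

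\begin{definition}
A pair $(A,O)$ is \emph{optimal} if every pair $(A',O')$ with $A\subset A'$ satisfies $\delta(A',O')\geq\delta(A,O)$, with strict inequality when $A'\neq A$.
\end{definition}

\begin{lemma}\label{lem:optimal}
\begin{itemize}
\item[(a)] For every connected, locally closed complex submanifold $\Sigma\subset\Omega$, there is an optimal pair $(A,O)$ with $\Sigma\subset A$ and $\delta(A,O)\le\dim\overline{F(\Sigma)}-\dim\Sigma$.
\item[(b)] If $(A,O)$ is optimal, then $A$ is a branch and $O=\overline{O_A}$. We call $A$ an optimal branch.
\item[(c)] As $A$ runs over the optimal branches, only finitely many subspaces $\fu_A\subset\fu$ occur.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A_1\supset\Sigma$ be a branch of the Zariski closure of $\pi(\Sigma)$, and let $A_2\supset A_1$ be a component of $F^{-1}(\overline{O_{A_1}})$. By Lemma~\ref{lem:d0}, $(A_2,\overline{O_{A_1}})$ is one of our pairs. By Theorem~\ref{thm:AS},
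\begin{equation}\label{eq:chain}
\delta(A_2,\overline{O_{A_1}})\le\dim O_{A_1}-\dim A_1\le\dim\overline{F(\Sigma)}-\dim\Sigma .
\end{equation}
Among the pairs with $A\supset\Sigma$, choose one for which $\delta$ is minimal and, subject to that, $\dim A$ is maximal. This proves (a).

Let $(A,O)$ be optimal, and take for $\Sigma$ the regular locus of $A$. The right side of \eqref{eq:chain} is then at most $\delta(A,O)$. By optimality, $A=A_1=A_2$ and all the inequalities are equalities. So $\overline{F(A)}$ has the same dimension as the two varieties $O$ and $\overline{O_A}$ which contain it. This proves (b).

For an optimal pair, we claim that
\begin{equation}\label{eq:stab}
\fu_{A,\R}=\{\,t\in\fu_\R\mid e^{st}O=O\text{ for all }s\in\R\,\}.
\end{equation}
The inclusion $\subset$ is clear. Let $t$ belong to the right side, and let $z\in A$. Since $O_A$ is open in $O$, taking tangent vectors at $F(z)$ gives $t\in\fg_{A,\C}+F^0\gl(V_\C)$. The image of $t$ in the mixed Hodge structure $\gl(V)/\fg_A$ is thus a real vector in $F^0\cap W_{-1}$, so it vanishes. This proves \eqref{eq:stab}.

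Optimality is a definable condition. By \eqref{eq:stab}, the spaces $\fu_{A,\R}$ therefore form a definable set of subspaces of $\fu_\R$. They are all rational, so this set is countable, and hence finite.
\end{proof}

The next proposition is the key step. Ax--Schanuel forces a certain intersection to be proper. A proper intersection survives translation by $\fu_A$, and horizontality then restricts the Hodge type of $U_A$. A similar tension between properness and horizontality is exploited for pure variations in \cite{BKU}. Recall that Nash means semialgebraic and real analytic.

\begin{proposition}\label{prop:AL}
Let $\Omega'\subset\Omega$ be definable, and let $N\subset H_\R$ be a connected Nash submanifold of positive dimension. Suppose that $B_\nu(\Omega')$ contains a non-empty open subset of $N$. Then there are an optimal branch $A$ meeting $\Omega'$ and a coset $P$ of $U_{A,\R}$ such that
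\begin{itemize}
\item[(a)] $N\subset P$;
\item[(b)] $B_\nu(A)$ contains a non-empty open subset of $P$;
\item[(c)] $U_A$ is semiabelian at every point of $A$.
\end{itemize}
\end{proposition}

\begin{proof}
Every non-empty open subset of $N$ has the same affine span as $N$. Choose a Nash chart of $N$ with source $\R^{\dim N}$ and image in $B_\nu(\Omega')$. By interpolating finitely many points in this chart, we find a Nash arc $b(\tau)$ in $N\cap B_\nu(\Omega')$ with the same affine span as $N$. Restricting to a subinterval does not change the span. By definable choice and analytic cell decomposition, we may therefore assume that there is an analytic arc $z(\tau)$ in $\Omega'$ with $b(\tau)\in\tilde\nu(z(\tau))$.

The Zariski closure $K\subset H_\C$ of the arc $b(\tau)$ is an irreducible curve. Consider the analytic set
$$
\E=\{\,(z,b)\in\Omega\times K\mid b\in\tilde\nu(z)\,\}.
$$
The projection $\E\to\Omega$ has finite fibers, because the affine space $\tilde\nu(z)$ has at most one real point and so cannot contain $K$. Among the irreducible components of $\E$ which contain the arc $(z(\tau),b(\tau))$, let $\Sigma$ be one of maximal dimension. The components which do not contain the arc meet it for only countably many $\tau$. Choose a point $(z_0,b_0)$ of the arc which lies on none of them. Every component through $(z_0,b_0)$ then maps non-constantly to $K$, so
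\begin{equation}\label{eq:fiber}
\dim_{z_0}\{\,z\in\Omega\mid b_0\in\tilde\nu(z)\,\}\le\dim\Sigma-1 .
\end{equation}

Let $R\subset\M\times K$ be the Zariski closure of $\{(F(z),b)\mid(z,b)\in\Sigma\}$. It is irreducible and dominates $K$. Apply Lemma~\ref{lem:optimal} to a small open piece of $\Sigma$ which embeds in $\Omega$. We obtain an optimal branch $A$ with
\begin{equation}\label{eq:defect}
\dim O_A-\dim A\le\dim R-\dim\Sigma .
\end{equation}
Since $\Sigma$ is irreducible, $A$ contains its whole projection to $\Omega$. In particular, $A$ contains the arc $z(\tau)$, and so meets $\Omega'$. By Lemma~\ref{lem:strict}(b), the arc $b(\tau)$ lies in $P=b_0+U_{A,\R}$. This gives (a).

The fiber $R_0$ of $R$ over $b_0$ is a subset of $\overline{O_A}$ of pure dimension $\dim R-1$, and it contains $F(z_0)$. Every filtration $\Phi\in R_0$ satisfies $n+b_0-c\in\Phi^0$. Hence \eqref{eq:fiber} and \eqref{eq:defect} give
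\begin{equation}\label{eq:proper}
\dim_{z_0}\bigl(A\cap F^{-1}(R_0)\bigr)\le\dim A+\dim R_0-\dim O_A .
\end{equation}
Near $F(z_0)$, the variety $\overline{O_A}$ agrees with the manifold $O_A$. Let $\chi$ be a holomorphic chart of $O_A$ at that point. Near $(z_0,F(z_0),0)$, consider the map
$$
A\times R_0\times\fu_{A,\C}\to\C^{\dim O_A}\times\fu_{A,\C},\qquad
(z,\Phi,t)\mapsto\bigl(\chi(F(z))-\chi(e^t\Phi),\,t\bigr).
$$
Its source has pure dimension. By \eqref{eq:proper}, its fiber through the base point has local dimension at most the dimension of the source minus that of the target. By semicontinuity of fiber dimension and Remmert's open mapping theorem, the map is open near the base point. So for each small $t\in\fu_{A,\C}$ there is a point $z\in A$ with $F(z)\in e^tR_0$. For this point,
\begin{equation}\label{eq:translate}
b_0+t(n)\in\tilde\nu(z).
\end{equation}
Taking $t$ real gives (b).

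By \eqref{eq:translate}, the image of the analytic set $\{(z,b)\in A\times(b_0+U_{A,\C})\mid b\in\tilde\nu(z)\}$ in $b_0+U_{A,\C}$ has non-empty interior. By Sard's theorem, the projection is submersive at some point $(z,b)$ of some smooth stratum. Now \eqref{eq:hor} gives $U_{A,\C}\subset F^{-1}(z)$. The Hodge numbers of $U_A$ are constant along $A$, so (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Let $A$ be an optimal branch. Using the trivialization on the component of $\Omega$ containing $A$, view $\fu_A$ as a multivalued flat subspace of $\H_\Q^m$. Let $T_A\subset S$ be the set of points at which some determination of $\fu_A$ is a Hodge substructure. It contains $\pi(A)$, and it is a closed algebraic subset by \cite[Corollary 1.4]{CDK}. By Lemma~\ref{lem:optimal}(c), there are only finitely many sets $T_A$. Let $S^\circ$ be the complement of those which are not equal to $S$. It does not depend on $\nu$.

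Suppose that $B_\nu(\pi^{-1}S^\circ)$ contains a semialgebraic arc. Proposition~\ref{prop:AL} gives an optimal branch $A$, meeting $\pi^{-1}S^\circ$, along which $U_A$ is non-zero and semiabelian. Then $T_A=S$. By Baire's theorem and analytic continuation, $\fu_A$ is a Hodge substructure at every point of the universal cover of $S$. The same is then true of $U_A=\fu_A(n)$, which is semiabelian everywhere because its Hodge numbers are constant. The sum of the monodromy translates of $U_A$ is a non-zero semiabelian subvariation of $\H$, contrary to the hypothesis.

So the Pila--Wilkie theorem applies to all the sets $B_\nu(\pi^{-1}S^\circ)$, which belong to one definable family. If $c$ is chosen as in Lemma~\ref{lem:bounded}, this set contains $O_\epsilon(|\nu|^\epsilon)$ integral points. Lemma~\ref{lem:count} completes the proof.
\end{proof}

\section{Equations for the Zero Locus}

We now prove Theorem~\ref{thm:main}. The case $w\le-3$ is elementary. There $F^{-1}$ contains no non-zero vector of $H_\R$, so by \eqref{eq:hor} the definable set $B_\nu(\Omega)$ contains no arc. It is therefore finite, and its cardinality is uniformly bounded by o-minimality. Lemma~\ref{lem:count} and \S\ref{ss:deg}(a) give the result.

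From now on, $w=-1$ or $w=-2$. By \S\ref{ss:deg}(a), the theorem follows from the case $T=S$ of the next statement.

\begin{proposition}\label{prop:induction}
Let $T\subset S$ be a closed subvariety. There is a constant $C_T$ with the following property. For every admissible normal function $\nu$ and every $p\in S-\ZZ(\nu)$, there is a closed algebraic subset $E\subset S$ such that
$$
\ZZ(\nu)\cap T\subset E,\qquad p\notin E,\qquad \deg E\le C_T|\nu|^e .
$$
\end{proposition}

\begin{proof}
We use induction on $\dim T$. The case of a point is clear, so let $\dim T>0$.

\emph{Step 1: splitting off the semiabelian part.}
Let $X$ be the normalization of $T$. Over its smooth locus $X^{sm}$, let $\H_1$ be the largest semiabelian subvariation of the pullback of $\H$. Let $\H_2$ be its orthogonal complement for a polarization. Give both the saturated lattices. Since $X$ is normal, $\pi_1(X^{sm})\to\pi_1(X)$ is onto. So $\H_1$ and $\H_2$ extend to local subsystems on $X$, and by continuity their fibers are Hodge substructures everywhere. The variation $\H_2$ has no non-zero semiabelian subvariation on any connected finite \'etale cover of $X^{sm}$, because the sum of the monodromy translates of such a subvariation would descend.

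The addition map
$$
J(\H_1)\times_XJ(\H_2)\to J(\H)\times_SX
$$
is a finite covering. Replace $X$ by a connected finite \'etale cover on which its kernel is constant, each $\nu_j$ lifts to a section $(\sigma_j,\mu_j)$, and $\H_{1,\Z}/3$ is constant. Let $f:X\to T$ be the resulting finite morphism. Then $f^*\nu$ has a fixed finite number of lifts, namely
\begin{equation}\label{eq:lifts}
(\sigma,\mu)=\sum_jn_j(\sigma_j,\mu_j)+(c_1,c_2)+\kappa .
\end{equation}
Here $\kappa$ runs over the kernel, and $c_1,c_2$ are the components of $c$. For $x\in X$, we have $\nu(f(x))=0$ if and only if one of these lifts vanishes at $x$.

Horizontality and admissibility depend only on the underlying rational variations. So $\sigma$ and $\mu$ are admissible normal functions on $X^{sm}$, and \eqref{eq:lifts} shows that $|\mu|\ll|\nu|$.

Let $\bar X\supset X$ be the normalization in $\C(X)$ of the projective closure of $T$. Embed it by a power of $f^*\mathcal O(1)$. Then $\deg f(D)\le\deg D$ for every closed algebraic subset $D\subset X$. Apply Theorem~\ref{thm:sub} to $\H_2$, with $\epsilon=1$. We obtain a dense Zariski open set $X^\circ\subset X^{sm}$, independent of $\nu$, such that the closure $Y_\mu$ of $\ZZ(\mu)\cap X^\circ$ in $X$ satisfies
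\begin{equation}\label{eq:Y}
\deg Y_\mu\ll|\nu| .
\end{equation}
By continuity, $\mu$ vanishes on all of $Y_\mu$.

\emph{Step 2: the height of $\sigma$.}
Put $J_1=J(\H_1)$. If $w=-2$, the monodromy of $\H_1$ is finite and trivial modulo $3$. It is therefore trivial, and $J_1$ is the product of $X$ with a torus. If $w=-1$, then $J_1$ is the pullback of a universal polarized abelian scheme with level structure. The classifying map is algebraic on $X^{sm}$ by Borel's theorem \cite{Bo}. A holomorphic map from a normal variety which is algebraic on a dense Zariski open set is a morphism, so $J_1$ is an abelian scheme over $X$.

In both cases $\sigma:X\to J_1$ is a morphism. Indeed, over $X^{sm}$ the total space of $J_1$ carries a tautological normal function, which is admissible because it is of geometric origin. The graph of $\sigma$ is the locus where this function agrees with the pullback of $\sigma$. It is algebraic by Theorem~\ref{thm:BP}, and we again extend from $X^{sm}$ to $X$.

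Fix a locally closed embedding $J_1\subset X\times\PP^q$ over $X$, taking the standard one in the case of a torus. Then $\sigma$ defines a rational map $\bar X\dashrightarrow\PP^q$, which is regular in codimension one. Let $h(\sigma)$ be the degree of the pullback of a general hyperplane. This is the Weil height of $\sigma$ over the function field $\C(X)$ \cite[Chapter 3]{La}. We claim that
\begin{equation}\label{eq:height}
h(\sigma)\ll|\nu|^e .
\end{equation}
If $w=-2$, then by \eqref{eq:lifts} the coordinates of $\sigma$ are constant multiples of monomials in fixed rational functions, with exponents $n_j$. The claim follows. If $w=-1$, then $h\ll1+\hat h$, where $\hat h$ is the N\'eron--Tate height of a symmetric ample line bundle on the generic fiber of $J_1$. The function $\hat h$ is a positive semidefinite quadratic form which vanishes on torsion sections and on the constant sections of a constant abelian subscheme \cite[Chapters 5 and 6]{La}. So $\hat h(\sigma)=\hat h(\sum_jn_j\sigma_j)\ll|\nu|^2$, which proves \eqref{eq:height}.

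\emph{Step 3: construction of $E$.}
If $p\notin T$, take $E=T$. Assume now that $p\in T$. Fix an integer $a$ such that the zero section is cut out in $J_1$ by forms of bidegree $(a,a)$. For each lift $(\sigma,\mu)$, let
$$
\Lambda_\mu=\{\,0_x\mid x\in Y_\mu\,\}\subset J_1 .
$$
By \S\ref{ss:deg}(a), this set is cut out in $J_1$ by forms of bidegree $(a+\deg Y_\mu,\,a)$.

If $x\in f^{-1}(p)$, then $\sigma(x)\notin\Lambda_\mu$. Otherwise $\sigma$ and $\mu$ would both vanish at $x$, and $\nu(p)$ would be zero. Since $f^{-1}(p)$ is finite, a general form $\Theta$ of the above bidegree which vanishes on $\Lambda_\mu$ is non-zero at all these points $\sigma(x)$. Let $D\subset X$ be the zero set of $\Theta\circ\sigma$. It is empty or of pure codimension one. It misses $f^{-1}(p)$, and it contains every point of $X^\circ$ at which $(\sigma,\mu)$ vanishes. By \eqref{eq:Y} and \eqref{eq:height},
$$
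\deg D\le(a+\deg Y_\mu)\deg X+a\,h(\sigma)\ll|\nu|^e .
$$

The set $f(X-X^\circ)$ is closed in $S$, has dimension less than $\dim T$, and depends on neither $\nu$ nor $p$. Apply the induction hypothesis to its irreducible components. Let $E$ be the union of the sets so obtained and of the sets $f(D)$, one for each lift \eqref{eq:lifts}. It has the required properties.
\end{proof}

\begin{remark}
After enlarging the constant, Corollary~\ref{cor:degree} and Theorem~\ref{thm:sub} remain true when each component is counted with its multiplicity in the zero scheme of $\nu$. Indeed, these multiplicities are bounded independently of $\nu$. Locally the zero scheme is defined by $\phi(z)=\tilde\nu(z)-b$, viewed as a map to a fixed complement $Q$ of $F^0$ in $H_\C$. Restrict $\phi$ to a transversal affine slice at a general point of a component of codimension $i$, and compose it with a general linear map $\ell:Q\to\C^i$. The multiplicity is at most the local degree of $\ell\phi$. For small general $\eta$, this degree is at most the number of isolated solutions of $\ell\phi=\eta$ on the slice. All the data vary in one definable family, so that number is uniformly bounded.
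\end{remark}

\section{Growth of the Torsion Locus}

We now prove Theorem~\ref{thm:growth}. In this section $\nu$ is fixed, and implied constants may depend on it. Write $\nu$ as in \eqref{eq:nu}, represent $k\nu$ by $(kn,kc)$, and put $B=B_\nu(\Omega)$. This is a bounded definable set, and $B_{k\nu}(\Omega)=kB$. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:k}
\deg\ZZ(k\nu)\ll\#(B\cap k^{-1}H_\Z).
\end{equation}

Let $\mathcal L$ consist of $0$ and the subspaces $U_A$ attached to the optimal branches. By Lemma~\ref{lem:optimal}(c), it is finite. For $U\in\mathcal L$, call a coset $P\subset H_\R$ of $U_\R$ \emph{filled} if $B$ contains a non-empty open subset of $P$. Call it \emph{maximal} if it is filled and lies in no larger filled coset. The points of $B$ are filled cosets, so the maximal cosets cover $B$.

\begin{lemma}\label{lem:rank}
A maximal coset $P$ which contains a rational point has dimension at most $\rho(\nu)$.
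\end{lemma}

\begin{proof}
We may assume that $\dim P>0$. Apply Proposition~\ref{prop:AL} with $N=P$. By maximality, $P$ is a coset of $U_{A,\R}$ for a branch $A$ such that $B_\nu(A)$ contains an open subset of $P$. Rational points are dense in $P$, so there are $z\in A$ and a rational $b\in P\cap\tilde\nu(z)$.

Let $f:Y\to S$ be a resolution of the subvariety of which $A$ is a branch. The monodromy of $Y$ normalizes $\fu_A$ and acts trivially on $V/H$, so it preserves $U_A$. Thus $U_A$ defines a saturated semiabelian subvariation $\U\subset f^*\H$. By Lemma~\ref{lem:strict}(a), the connected group $G_A(\C)$ fixes $v=n+b-c$ modulo $U_{A,\C}$. For $z'\in A$ we have $F(z')=gF(z)$ with $g\in G_A(\C)$, and then $gv\in F^0(z')$. Hence $\tilde\nu(z')$ meets $b+U_{A,\C}$.

Choose $l\geq1$ such that $lb$ is integral. The image of $lf^*\nu$ in $J(f^*\H/\U)$ vanishes on an open subset of $Y$, and therefore everywhere. So $lf^*\nu$ is a section of $J(\U)$. It is dominant, because the vectors $l(b'-b)$ with $b'\in B_\nu(A)\cap P$ represent values of it.
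\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
For $U\in\mathcal L$, the maximal cosets of $U_\R$ form a bounded definable set $B_U\subset H_\R/U_\R$. Suppose that $B_U$ contains an embedded Nash arc, and let $N\subset H_\R$ be its preimage. This is a connected Nash manifold of dimension $\dim U+1$. The definable set $B\cap N$ has the same dimension, so it contains an open subset of $N$. By Proposition~\ref{prop:AL}, $N$ lies in a filled coset, which contradicts maximality.

By the Pila--Wilkie theorem, only $O(k^\epsilon)$ maximal cosets therefore meet $k^{-1}H_\Z$. By Lemma~\ref{lem:rank} and the boundedness of $B$, each of them contains $O(k^{\rho(\nu)})$ points of $B\cap k^{-1}H_\Z$. The upper bound now follows from \eqref{eq:k}.

For the lower bound, choose $f:Y\to S$, $\U$ of rank $\rho(\nu)$ and $l\geq1$ such that $lf^*\nu$ is a dominant section of $J(\U)$. Cover the universal cover of $Y$ by countably many compact balls, so small that on each of them $f$ lifts to a ball of $\Omega$ on which $\pi$ is injective. If $z$ is the lift of $f(y)$, then $u\in U_\R$ represents $l\nu(f(y))$ exactly when $(u+\lambda)/l\in\tilde\nu(z)$ for some $\lambda\in H_\Z$. By Baire's theorem, we obtain an open ball $\Delta\subset\Omega$ on which $\pi$ is injective, a compact set $K\subset\Delta$ and a coset $P=l^{-1}\lambda+U_\R$ such that $B_\nu(K)$ contains a non-empty open subset of $P$.

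If $k$ is a large multiple of $l$, the set $B_\nu(K)$ thus contains $\gg k^{\rho(\nu)}$ points of $k^{-1}H_\Z$. Now $\pi^{-1}\ZZ(k\nu)$ is the disjoint, locally finite union of the analytic sets
$$
\{\,z\in\Omega\mid b\in\tilde\nu(z)\,\},\qquad b\in k^{-1}H_\Z .
$$
So $\Delta\cap\pi^{-1}\ZZ(k\nu)$ has $\gg k^{\rho(\nu)}$ irreducible components which meet $K$. By Lelong's inequality, the image in $S$ of each of them has Fubini--Study volume $\gg1$, measured in its own dimension. By Wirtinger's theorem, the sum of these volumes is $\ll\deg\ZZ(k\nu)$. This gives the lower bound.
\end{proof}

\begin{thebibliography}{CDMZ}

\bibitem[An]{An} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[ACZ]{ACZ} Y.~Andr\'e, P.~Corvaja and U.~Zannier, \emph{The Betti map associated to a section of an abelian scheme}, Invent. Math. 222 (2020).

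\bibitem[BBKT]{BBKT} B.~Bakker, Y.~Brunebarbe, B.~Klingler and J.~Tsimerman, \emph{Definability of mixed period maps}, J. Eur. Math. Soc. 26 (2024); arXiv:2006.12403.

\bibitem[BKU]{BKU} G.~Baldi, B.~Klingler and E.~Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem[BU]{BU} G.~Baldi and D.~Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, arXiv:2406.16628.

\bibitem[Bo]{Bo} A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).

\bibitem[BP1]{BP1} P.~Brosnan and G.~Pearlstein, \emph{The zero locus of an admissible normal function}, Ann. of Math. 170 (2009).

\bibitem[BP2]{BP2} P.~Brosnan and G.~Pearlstein, \emph{Zero loci of admissible normal functions with torsion singularities}, arXiv:0803.3365.

\bibitem[BP3]{BP3} P.~Brosnan and G.~Pearlstein, \emph{On the algebraicity of the zero locus of an admissible normal function}, Compos. Math. 149 (2013); arXiv:0910.0628.

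\bibitem[CDK]{CDK} E.~Cattani, P.~Deligne and A.~Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).

\bibitem[Ch]{Ch} K.~C.~T.~Chiu, \emph{Ax--Schanuel for variations of mixed Hodge structures}, Math. Ann. (2025).

\bibitem[CDMZ]{CDMZ} P.~Corvaja, J.~Demeio, D.~Masser and U.~Zannier, \emph{On the torsion values for sections of an elliptic scheme}, arXiv:1909.01253.

\bibitem[DM]{DM} L.~van den Dries and C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[Ga]{Ga} Z.~Gao, \emph{Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compos. Math. 156 (2020).

\bibitem[GK]{GK} Z.~Gao and B.~Klingler, \emph{The Ax--Schanuel conjecture for variations of mixed Hodge structures}, Math. Ann. 388 (2024); arXiv:2101.10938.

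\bibitem[GZ]{GZ} Z.~Gao and S.-W.~Zhang, \emph{Rank of normal functions and Betti strata}, arXiv:2601.11805.

\bibitem[HP]{HP} P.~Habegger and J.~Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[KNU]{KNU} K.~Kato, C.~Nakayama and S.~Usui, \emph{Moduli of log mixed Hodge structures}, Proc. Japan Acad. Ser. A 86 (2010).

\bibitem[KT]{KT} M.~Kerr and S.~Tayou, \emph{On the torsion locus of the Ceresa normal function}, arXiv:2406.19366.

\bibitem[La]{La} S.~Lang, \emph{Fundamentals of Diophantine Geometry}, Springer, 1983.

\bibitem[PW]{PW} J.~Pila and A.~J.~Wilkie, \emph{The rational points of a definable set}, Duke Math. J. 133 (2006).

\bibitem[PZ]{PZ} J.~Pila and U.~Zannier, \emph{Rational points in periodic analytic sets and the Manin--Mumford conjecture}, Rend. Lincei Mat. Appl. 19 (2008).

\bibitem[Sa1]{Sa1} M.~Saito, \emph{Admissible normal functions}, J. Algebraic Geom. 5 (1996).

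\bibitem[Sa2]{Sa2} M.~Saito, \emph{Hausdorff property of the N\'eron models of Green, Griffiths and Kerr}, arXiv:0803.2771.

\bibitem[Sc]{Sc} C.~Schnell, \emph{Complex analytic N\'eron models for arbitrary families of intermediate Jacobians}, Invent. Math. 188 (2012).

\bibitem[SZ]{SZ} J.~Steenbrink and S.~Zucker, \emph{Variation of mixed Hodge structure. I}, Invent. Math. 80 (1985).

\bibitem[U1]{U1} D.~Urbanik, \emph{Degrees of Hodge loci}, arXiv:2412.08924.

\bibitem[U2]{U2} D.~Urbanik, \emph{On the complexity of atypical special points}, preprint, 2025.

\end{thebibliography}
\end{document}
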